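\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\msc}[1]{\mathscr{#1}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cont}{Cont}

\title[Von Staudt and Kummer congruences in Gromov-Witten theory]{Arithmetic of higher genus Gromov-Witten potentials: von Staudt and Kummer congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

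\begin{document}

\begin{abstract}
We extend the $p$-adic theory of instanton numbers from genus zero to higher genus for the Calabi-Yau threefolds $Z_5$, $Z_6$, $Z_8$, and $Z_{10}$. The potentials $F_g$ satisfy Kummer congruences in $g$ and interpolate to a family of $p$-adic modular forms. When $p=2g+1\geq 7$ is prime, we compute the polar part at $p$ of the entire holomorphic ambiguity in closed form. We also obtain congruences for the Gopakumar-Vafa invariants of every genus $g \geq 2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Historical overview}

The genus $g$ Gromov-Witten potential $F_g$ of a compact Calabi-Yau threefold is often compared to a quasimodular form of weight $2g-2$. The comparison is well understood at the level of differential rings. Classical modular forms also have an arithmetic theory, which begins with the congruences of von Staudt-Clausen and Kummer and leads to Serre's $p$-adic families~\cite{serre} and to congruences for special values~\cite{katz}. The following developments bear on whether the $F_g$ have such a theory.
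\begin{itemize}
\item Bershadsky-Cecotti-Ooguri-Vafa~\cite{bcov} proposed a Feynman rule expressing $F_g$ through lower genus potentials and a polynomial $f_g$, the \textit{holomorphic ambiguity}. Yamaguchi-Yau~\cite{yy} proposed a finitely generated ring containing the normalized potentials, which is studied as a ring of modular forms in~\cite{amsy}.
\item For the quintic, both proposals are theorems of Chang-Guo-Li~\cite{cgl1,cgl2}; see also Guo-Janda-Ruan~\cite{gjr}. Lei~\cite{lei1,lei2} proved them for $Z_6$, $Z_8$, and $Z_{10}$. These theorems leave $f_g$ undetermined. In physics it is computed one genus at a time from boundary conditions~\cite{hkq,hecht}.
\item Gopakumar-Vafa~\cite{gv} predicted that the $F_g$ are governed by integers $n_{g,d}$, and Ionel-Parker~\cite{ip} proved this. The constant terms were found by Faber-Pandharipande~\cite{fp}.
\item In genus zero there is a $p$-adic theory going back to Dwork~\cite{dwork}. Stienstra~\cite{stienstra}, Kontsevich-Schwarz-Vologodsky~\cite{ksv}, and Beukers-Vlasenko~\cite{bv1} related the $n_{0,d}$ to the Frobenius matrix of the mirror family. The constant term of this matrix involves $\zeta_p(3)$; see~\cite{shapiro,cos,kedlaya,bv2}.
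\end{itemize}
To our knowledge, the last item has had no counterpart in higher genus. The purpose of this paper is to provide one, and to use it to compute part of the holomorphic ambiguity in infinitely many genera.

\subsection{Setup and past work}

Let $Z = Z_k \subset \P(a_1,\ldots,a_5)$ be a smooth hypersurface of degree $k = \sum a_i$, where the weights are $(1^5)$, $(1^4,2)$, $(1^4,4)$, or $(1^3,2,5)$. Its degree is $\kappa = k/\prod a_i$ and its Euler characteristic is $\chi = \frac{\kappa}{3}(\sum a_i^3 - k^3)$. Set
\begin{equation}\label{eqn:cd}
c_d(\eps) \coloneqq \frac{\prod_{m=1}^{kd}(k\eps+m)}{\prod_{i=1}^5\prod_{m=1}^{a_id}(a_i\eps+m)} = r^d\prod_{j=0}^{d-1}\frac{\prod_{i=1}^4(\eps+\alpha_i+j)}{(\eps+1+j)^4} \eqqcolon \sum_{j\geq 0}c_{d,j}\eps^j,
\end{equation}
with constants as in Table~\ref{tab:data}. Note that $\alpha_i+\alpha_{5-i}=1$.

\begin{table}[htb]
\centering
\caption{Numerical data of $Z_k$}\label{tab:data}
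\begin{tabular}{ccccccc}
\toprule
$k$ & $k\cdot(\alpha_1,\ldots,\alpha_4)$ & $r$ & $\kappa$ & $\chi$ & $n_{0,1}$ & $n_{0,2}$\\
\midrule
$5$ & $(1,2,3,4)$ & $5^5$ & $5$ & $-200$ & $2875$ & $609250$\\
$6$ & $(1,2,4,5)$ & $2^43^6$ & $3$ & $-204$ & $7884$ & $6028452$\\
$8$ & $(1,3,5,7)$ & $2^{16}$ & $2$ & $-296$ & $29504$ & $128834912$\\
$10$ & $(1,3,7,9)$ & $2^85^5$ & $1$ & $-288$ & $231200$ & $12215785600$\\
\bottomrule
\end{tabular}
\end{table}

We use the notation
\begin{gather*}
I_j \coloneqq \sum_{d\geq 0}c_{d,j}q^d, \qquad Q \coloneqq qe^{I_1/I_0}, \qquad D \coloneqq q\frac{d}{dq}, \qquad \vartheta \coloneqq Q\frac{d}{dQ},\\
I_{11} \coloneqq \frac{DQ}{Q}, \qquad Y \coloneqq \frac{1}{1-rq}, \qquad X \coloneqq 1-Y, \qquad K \coloneqq \frac{Y}{I_0^2I_{11}^3}.
\end{gather*}
The mirror map lies in $q+q^2\Z[[q]]$ by~\cite{ly,kr}. Hence $\Z[[Q]]=\Z[[q]]$, and $I_0$, $I_{11}$, $K$ all lie in $1+q\Z[[q]]$.

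Let $F_g = \sum_d N_{g,d}Q^d$ be the genus $g$ potential, with the usual logarithmic terms added when $g\leq 1$. By~\cite{ip} and~\cite{fp}, there are integers $n_{h,d}$ such that
\begin{gather}
\sum_{g\geq 0,\,d\geq 1}N_{g,d}\lambda^{2g-2}Q^d = \sum_{h\geq 0}\sum_{d,m\geq 1}\frac{n_{h,d}}{m}\Big(2\sin\frac{m\lambda}{2}\Big)^{2h-2}Q^{md}, \label{eqn:gv}\\
N_{g,0} = \frac{(-1)^{g-1}\chi\,\B_{2g}\B_{2g-2}}{4g(2g-2)(2g-2)!} \qquad (g\geq 2), \label{eqn:fp}
\end{gather}
where the $\B_n$ are the Bernoulli numbers. Define the cubic form
\[ \msc{C}(x_0,x_1,x_2,x_3) \coloneqq \frac{\kappa}{2}\Big(x_0x_1x_2-\frac{x_1^3}{3}-x_0^2x_3\Big). \]
We will use the genus zero mirror theorem in the following form.

\begin{thm}[\cite{givental,lly,cclt}]\label{thm:mirror}
Let $\msc{F} \coloneqq \sum_d n_{0,d}\Li_3(Q^d)$. Then
\[ I_0^3\msc{F} = \msc{C}(I_0,I_1,I_2,I_3) \qquad\text{and}\qquad \kappa K = \kappa+\vartheta^3\msc{F}, \]
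and the Picard-Fuchs operator factors as
\begin{equation}\label{eqn:pf}
\msc{L} \coloneqq D^4-rq\prod_{i=1}^4(D+\alpha_i) = \frac{I_{11}}{I_0}\circ\vartheta^2\circ\frac{1}{K}\circ\vartheta^2\circ\frac{1}{I_0}.
\end{equation}
\end{thm}

The generators of Yamaguchi-Yau are $X$, $A \coloneqq DI_{11}/I_{11}$, and $B_m \coloneqq D^mI_0/I_0$. They lie in $\Z[[q]]$, and the ring
\[ \msc{R} \coloneqq \Z[\tfrac{1}{30}][A,B_1,B_2,B_3,X] \]
is stable under $D$ by the relations in~\cite{yy}. For $2g-2+m>0$, set
\[ P_{g,m} \coloneqq (\kappa Y)^{g-1}I_{11}^mI_0^{2-2g}\,\vartheta^mF_g \qquad\text{and}\qquad P_g \coloneqq P_{g,0}. \]
Then $P_{0,3}=1$, the genus one formulae of~\cite{zinger,lei1} show that $P_{1,1}\in\msc{R}$, and
\begin{equation}\label{eqn:recursion}
P_{g,m+1} = \big(D+(g-1)(2B_1+X)-mA\big)P_{g,m}.
\end{equation}

Let $\Gamma$ be a stable graph without legs. Define $\Cont_\Gamma$ by summing, over all labelings of the half-edges by $\varphi$ or $\psi$, the product of the following factors:
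\begin{itemize}
\item An edge labeled $\varphi\varphi$, $\varphi\psi$, or $\psi\psi$ contributes respectively
\[ A+2B_1, \qquad -B_2, \qquad -B_3+(B_1-X)B_2-(\alpha_1\alpha_4+\alpha_2\alpha_3)B_1X. \]
\item A vertex of genus $h$ with $m$ labels $\varphi$ and $n$ labels $\psi$ contributes
\[ P_{h,m}\prod_{j=0}^{n-1}(2h-2+m+j) \]
if $2h-2+m>0$. It contributes $(n-1)!(\frac{\chi}{24}-1)$ if $(h,m)=(1,0)$, and $0$ otherwise.
\end{itemize}

\begin{thm}[Feynman rule, \cite{cgl2,lei2}]\label{thm:feynman}
For $g\geq 2$, the sum
\[ f_g \coloneqq \sum_{\Gamma}\frac{\Cont_\Gamma}{|\Aut\Gamma|} \]
over stable graphs of genus $g$ is a polynomial in $X$ with rational coefficients, of degree at most $3g-3$. Consequently $P_g\in\msc{R}\otimes\Q$.
\end{thm}

\subsection{The von Staudt-Clausen theorem}

For a prime $p\geq 7$, the truncated periods
\[ T_j \coloneqq \sum_{d=0}^{p-1}c_{d,j}q^d \]
lie in $\Z_{(p)}[q]$ by~\eqref{eqn:cd}. The polynomial $T_0$ lies in $\Z[q]$ for every $p$.

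\begin{defn}
For $p\geq 7$, define
\[ C_p \coloneqq \msc{C}(T_0,T_1,T_2,T_3)-\frac{\chi\,\B_{p-3}}{6}\,T_0^3. \]
\end{defn}

Our first result identifies the largest prime that can occur in the denominator of the holomorphic ambiguity and computes the residue there.

\begin{thm}[Lemma~\ref{lem:integral} and Theorem~\ref{thm:staudt}]\label{thm:staudtintro}
Let $g\geq 2$ and let $p\geq 7$ be prime.
\begin{enumerate}
\item If $p>2g+1$, then $f_g\in\Z_{(p)}[X]$.
\item If $p=2g+1$, then $pf_g\in\Z_{(p)}[X]$ and
\[ pf_g \equiv (-1)^g\,2\kappa^{g-1}\,\frac{C_p(q)}{(1-rq)^{3g}} \not\equiv 0 \pmod p. \]
\end{enumerate}
\end{thm}

Thus all $3g-2$ coefficients of $pf_g$ are known modulo $p$. The same polynomial $C_p$ gives the leading polar term of $F_g$ whenever $p-1$ divides $2g$ (Corollary~\ref{cor:denominator}). The degree bound on $f_g$ also forces $(1-rq)^3$ to divide $C_p$ modulo $p$, which is a congruence between $\B_{p-3}$ and truncated hypergeometric sums.

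\begin{rmk}
For the quintic with $p=7$ and $g=3$, we have $r\equiv 3$ and
\begin{align*}
T_0&\equiv 1+q, & T_2&\equiv q+5q^2+3q^3+2q^4,\\
T_1&\equiv 3q^2, & T_3&\equiv 5q+q^2+5q^3+6q^4+3q^5.
\end{align*}
This gives $C_7\equiv(1-3q)^3(2+q+3q^3+4q^4)$ and
\[ 7f_3 \equiv -\big(2Y^6+2XY^5+3X^3Y^3+X^4Y^2\big) \pmod 7. \]
The coefficient of $X^6$ is $2\equiv 7\cdot\frac{1}{1008}$. This agrees with the leading conifold coefficient $\frac{\B_6}{24}=\frac{1}{1008}$ of~\cite{hkq}, which plays no role in our proof.
\end{rmk}

\subsection{Kummer congruences and $p$-adic modularity}

For $g\geq 2$, write $w=2g-2$ and
\[ G_w \coloneqq (-1)^{g-1}\,w!\,F_g. \]
Let $p$ be odd. A \textit{weight} is an even element of $\varprojlim\Z/(p-1)p^n\Z$. We write $w_i\to w$ if the $w_i$ are even integers that tend to $+\infty$ as real numbers and to $w$ as weights. Define
\[ \Phi_p \coloneqq -\frac{\chi}{2}\zeta_p(3)+\sum_{d\geq 1}n_{0,d}\sum_{p\nmid m}\frac{Q^{md}}{m^3}, \qquad\text{where } \zeta_p(3) \coloneqq \lim_{w_i\to-2}\zeta(1-w_i). \]

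\begin{thm}[Theorem~\ref{thm:kummer}]\label{thm:kummerintro}
Let $p$ be an odd prime and let $w_i\to w$. If $w\neq 0,-2$, then the $G_{w_i}$ converge to a series $G_w^*$ depending only on $w$. If $w=-2$, then
\[ \lim\,(w_i+2)G_{w_i} = \Big(1-\frac1p\Big)\Phi_p. \]
\end{thm}

This uses only~\eqref{eqn:gv} and~\eqref{eqn:fp}. The Feynman rule shows that the limits are again modular, in the following sense.

\begin{defn}
Let $\msc{K}_p\subset\Z_p[[q]]$ consist of the series that, for every $n$, are congruent modulo $p^n$ to a quotient $f/f'$ with $f,f'\in\Z_p[q]$ and $f'(0)=1$. We will see that $u \coloneqq T_0I_0^{p-1}$ is congruent to $1$ modulo $p$. For a weight $w=w_0+(p-1)s$ with $w_0\in\Z$ and $s\in\Z_p$, the space of \textit{$p$-adic modular forms of weight $w$} is
\[ \msc{M}_w \coloneqq I_0^{w_0}u^s\cdot\msc{K}_p[\tfrac1p]. \]
It is independent of the choice of $w_0$ because $T_0$ is a unit of $\msc{K}_p$.
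\end{defn}

\begin{thm}[Theorem~\ref{thm:modular}]\label{thm:modularintro}
For every odd prime $p$ and every weight $w\neq 0,-2$, we have $G_w^*\in\msc{M}_w$. In addition, $\Phi_p\in\msc{M}_{-2}$. If $p>k$, then $-\frac{\chi}{2}\zeta_p(3)$ is the only constant term for which this last statement holds.
\end{thm}

The series $\Phi_p$ is essentially the entry of the Frobenius matrix studied in~\cite{ksv}. At primes of good reduction, the assertions about $\Phi_p$ alone should therefore be regarded as a new derivation of the constant known from~\cite{shapiro,kedlaya,bv2}. What is new is that $\Phi_p$ is the residue at $g=0$ of a family formed by the higher genus potentials, so that $\zeta_p(3)$ arises from the constant map invariants~\eqref{eqn:fp}. Passing to the limit in the constant term is Serre's idea~\cite{serre}.

Finally, modularity constrains the Gopakumar-Vafa invariants themselves.

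\begin{thm}[Theorem~\ref{thm:periodic}]\label{thm:periodicintro}
Let $g\neq 1$ and let $p\geq 7$ be a prime with $p>2g+1$. There are integers $j_0\geq 0$ and $e\geq 1$ such that
\[ n_{g,\,p^{j+e}d}\equiv n_{g,\,p^jd} \pmod p \qquad\text{for all } j\geq j_0 \text{ and all } d\geq 1. \]
\end{thm}

We emphasize that we do not determine $f_g$ itself. Our closed formula concerns only its polar part at $p=2g+1$.

\subsection{Outline}

The remaining sections proceed as follows:
\begin{itemize}
\item In \S 2, we separate the Bernoulli numbers in the multiple cover formula and prove Theorem~\ref{thm:kummerintro}.
\item In \S 3, we show that the generators of $\msc{R}$ lie in $\msc{K}_p$ and deduce Theorem~\ref{thm:modularintro}.
\item In \S 4, we show that only the leading graph of the Feynman rule has a pole at $p=2g+1$. The degree bound then reduces Theorem~\ref{thm:staudtintro} to the computation of one coefficient.
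\item In \S 5, we apply the Cartier operator to obtain Theorem~\ref{thm:periodicintro}.
\end{itemize}

\subsection{Conventions}

The following conventions are in force throughout:
\begin{itemize}
\item Series in $Q$ are regarded as series in $q$ through the mirror map. Congruences are coefficientwise, and $p$-adic limits are uniform in the coefficients.
\item On $\F_p[[Q]]=\F_p[[q]]$, we write $U(\sum b_dQ^d)=\sum b_{pd}Q^d$ and $U_q(\sum b_dq^d)=\sum b_{pd}q^d$. Both send $f^pf'$ to $f$ times the image of $f'$. Since the Cartier operator on differentials does not depend on the coordinate,
\begin{equation}\label{eqn:cartier}
U_q(fI_{11}) = U(f)\,I_{11}.
\end{equation}
\item A \textit{differential constant} is an element of $\F_p[[q^p]]=\F_p[[Q^p]]$. Because $\vartheta$ is diagonal on monomials in $Q$, any element of $\F_p[[Q]]$ killed by a power of $\vartheta$ is a differential constant.
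\end{itemize}

\section{Interpolation in the genus}

In this section, we will determine how $G_w$ depends on $w$. Here $p$ is any odd prime.

\subsection{The multiple cover formula}

\begin{defn}
For an even integer $w\geq 2$ and $h\geq 2$, define
\begin{align*}
\gamma_h(w) &\coloneqq \sum_{j=1-h}^{h-1}(-1)^j\binom{2h-2}{h-1+j}j^w,\\
E_w &\coloneqq -\frac{\chi}{2}\zeta(1-w)+\sum_{d,m\geq 1}n_{0,d}\,m^{w-1}Q^{md},\\
H_w &\coloneqq \sum_{h\geq 2}\gamma_h(w)\sum_{d,m\geq 1}n_{h,d}\,m^{w-1}Q^{md}.
\end{align*}
\end{defn}

Up to sign, $\gamma_h(w)$ is a finite difference of order $2h-2$ of the polynomial $x^w$. It is therefore divisible by $(2h-2)!$, vanishes when $2h-2>w$, and equals $\pm w!$ when $2h-2=w$. In particular, $H_w\in\Z[[Q]]$.

\begin{lem}\label{lem:decomposition}
For every even $w\geq 2$, we have
\[ G_w = \frac{\B_{w+2}}{w+2}E_w+H_w. \]
\end{lem}

\begin{proof}
Let $w=2g-2$. The coefficient of $(-1)^{g-1}\lambda^w/w!$ in $(2\sin\frac{\lambda}{2})^{2h-2}$ is $\frac{\B_{w+2}}{w+2}$ for $h=0$ and is $0$ for $h=1$. For $h\geq 2$ it is $\gamma_h(w)$, as we see by expanding $(2-e^{i\lambda}-e^{-i\lambda})^{h-1}$. Together with~\eqref{eqn:gv}, this gives the terms of positive degree. The constant terms agree by~\eqref{eqn:fp} and the formula $\zeta(1-w)=-\B_w/w$.
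\end{proof}

\subsection{Congruences and limits}

We recall three classical facts, for which see~\cite[Chapter 5]{washington}. In the first two, $w$ and $w'$ are positive even integers.
\begin{enumerate}
\item[(B1)] If $p-1$ divides $w$, then $p\B_w\equiv-1\pmod p$. Otherwise, $\B_w/w\in\Z_{(p)}$.
\item[(B2)] If $p-1\nmid w$, $w\equiv w'\pmod{(p-1)p^n}$, and $w,w'\geq n+2$, then $\B_w/w\equiv\B_{w'}/w'\pmod{p^{n+1}}$.
\item[(B3)] If $w_i\to w\neq 0$, then $\B_{w_i}/w_i$ has a limit in $\Q_p$ depending only on $w$. If $w_i\to 0$, then $\B_{w_i}$ tends to $1-\frac1p$.
\end{enumerate}
For $p\geq 5$, it follows that $\Phi_p\in\Z_p[[Q]]$ and
\begin{equation}\label{eqn:constant}
\Phi_p(0)\equiv\frac{\chi}{2}\cdot\frac{\B_{p-3}}{p-3}\equiv-\frac{\chi\,\B_{p-3}}{6} \pmod p.
\end{equation}

\begin{thm}\label{thm:kummer}
The series $G_w$ have the following properties.
\begin{enumerate}
\item If $w,w'\geq n+2$ are even, $w\equiv w'\pmod{(p-1)p^n}$, and $w\not\equiv 0,-2\pmod{p-1}$, then $G_w\equiv G_{w'}\pmod{p^{n+1}}$.
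\item If $w_i\to w\neq 0,-2$, then the $G_{w_i}$ have a limit $G_w^*$ depending only on $w$.
\item If $w_i\to-2$, then $(w_i+2)G_{w_i}$ tends to $(1-\frac1p)\Phi_p$.
\item If $p\geq 5$ and $p-1$ divides $2g$, then
\[ (-1)^g\,2gp\,(2g-2)!\,F_g\equiv\Phi_p \pmod p. \]
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $w\equiv w'\pmod{(p-1)p^n}$ and $w,w'\geq n+2$. Then $m^{w-1}\equiv m^{w'-1}$ and $m^w\equiv m^{w'}$ modulo $p^{n+1}$ for every integer $m$, with both sides vanishing when $p\mid m$. As the $n_{h,d}$ are integers, we obtain
\[ H_w\equiv H_{w'} \qquad\text{and}\qquad E_w-E_w(0)\equiv E_{w'}-E_{w'}(0) \pmod{p^{n+1}}. \]
Parts (1) and (2) now follow from Lemma~\ref{lem:decomposition} and (B1)--(B3).

The same congruences show that $E_{w_i}$ tends to $\Phi_p$ when $w_i\to-2$, and that $E_w\equiv\Phi_p\pmod p$ when $p\geq 5$ and $w\equiv-2\pmod{p-1}$. Applying (B3) and (B1) to
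\[ (w+2)G_w = \B_{w+2}E_w+(w+2)H_w \]
gives (3) and (4), respectively.
\end{proof}

\section{Modularity of the family}

In this section, we will show that each $G_w$ lies in $\msc{M}_w$ and then pass to the limit. The prime $p$ is odd and may divide $k$.

The set $\msc{K}_p$ is a ring. It is closed under $D$, under $p$-adic limits, and under inversion of series with unit constant term. It is also saturated:
\begin{equation}\label{eqn:saturated}
\msc{K}_p[\tfrac1p]\cap\Z_p[[q]] = \msc{K}_p.
\end{equation}
Indeed, if $f'\cdot p\phi\equiv f\pmod{p^{n+1}}$ with $\phi\in\Z_p[[q]]$, then $p$ divides the polynomial $f$ and $f'\phi\equiv f/p\pmod{p^n}$.

\subsection{The Hasse invariant}

Let $\Delta(x) \coloneqq \lfloor kx\rfloor-\sum_i\lfloor a_ix\rfloor$. This function has period $1$, and for $0\leq x<1$ it counts the indices $i$ with $\alpha_i\leq x$. The next lemma is standard.

\begin{lem}\label{lem:hasse}
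We have $I_0\equiv T_0I_0^p\pmod p$. The reduction of $T_0$ has degree $\lfloor\frac{p-1}{k}\rfloor$.
\end{lem}

\begin{proof}
The integer $c_{n,0}$ is the coefficient of $\prod x_i^{a_in}$ in $(x_1+\cdots+x_5)^{kn}$, and its $p$-adic valuation is $\sum_{j\geq 1}\Delta(n/p^j)$. Write $n=d+pe$ with $0\leq d<p$. If $kd\geq p$, then $\Delta(n/p)=\Delta(d/p)\geq 1$, so $p$ divides both $c_{n,0}$ and $c_{d,0}$. If $kd<p$, then $c_{d,0}$ is a unit, and the congruence
\[ \Big(\sum x_i\Big)^{kn}\equiv\Big(\sum x_i\Big)^{kd}\Big(\sum x_i^p\Big)^{ke} \]
gives $c_{n,0}\equiv c_{d,0}c_{e,0}$. Hence $I_0(q)\equiv T_0(q)I_0(q^p)\equiv T_0I_0^p$.
\end{proof}

\subsection{Rationality of the generators}

At primes of good reduction, statements of the following kind are usually deduced from a Frobenius structure, as in~\cite{dwork,bv1}. We give an argument that uses only integrality.

\begin{lem}\label{lem:halving}
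Let $f\in\Z_p[[q]]$ and $v\in\Z_p[[q]]^\times$. If $D(vDf)\equiv 0\pmod{p^{2m}}$, then $Df\equiv 0\pmod{p^m}$.
\end{lem}

\begin{proof}
Otherwise $vDf=p^j\phi$ with $j<m$ and $\phi\not\equiv 0\pmod p$. Let $\nu$ be the least index for which the coefficient of $q^\nu$ in $\phi$ is a unit. Since $D\phi\equiv 0\pmod{p^{2m-j}}$, the integer $\nu$ is divisible by $p^{2m-j}$. The coefficient of $q^\nu$ in $v^{-1}\phi$ is a unit, so that of $Df$ has valuation exactly $j$. But this coefficient is a multiple of $\nu$, so $j\geq 2m-j$, a contradiction.
\end{proof}

\begin{lem}\label{lem:descent}
Let $M$ be a polynomial in $D$ with coefficients in $\msc{K}_p$. Suppose that
\[ M = v_0\circ D\circ v_1\circ D\circ\cdots\circ v_{s-1}\circ D\circ y^{-1} \]
with $v_0,\ldots,v_{s-1},y\in\Z_p[[q]]^\times$. Then $Dy/y\in\msc{K}_p$.
\end{lem}

\begin{proof}
Fix $m\geq 1$, and set $n=2^{s-1}m$, $\Lambda=\Z/p^n$, and $t=q^{p^n}$. After multiplying $M$ on the left by a polynomial with constant term $1$, we may assume that its reduction modulo $p^n$ has polynomial coefficients. Since $Dt=0$ in $\Lambda[q]$, this reduction is a $\Lambda[t]$-linear endomorphism of $\Lambda[q]$.

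Now $\Lambda[[q]]=\Lambda[q]\otimes_{\Lambda[t]}\Lambda[[t]]$, and $\Lambda[[t]]$ is flat over $\Lambda[t]$. The kernel of $M$ on $\Lambda[[q]]$ is therefore spanned over $\Lambda[[t]]$ by polynomials. It contains $y$, so it contains the reduction of some $y_n\in\Z_p[q]$ with unit constant term.

Applying Lemma~\ref{lem:halving} $s-1$ times to the congruence $My_n\equiv 0\pmod{p^n}$, we find $D(y_n/y)\equiv 0\pmod{p^m}$. Thus $Dy/y\equiv Dy_n/y_n\pmod{p^m}$.
\end{proof}

\begin{cor}\label{cor:generators}
The series $A,B_1,B_2,B_3,X$ lie in $\msc{K}_p$. Consequently, $G_w\in\msc{M}_w$ for every even integer $w\geq 2$.
\end{cor}

\begin{proof}
The claim for $X$ is clear. The operator $\msc{L}$ has coefficients in $\Z[q]$, and substituting $\vartheta=I_{11}^{-1}D$ in~\eqref{eqn:pf} gives
\[ \msc{L} = \frac{1}{I_0}\circ D\circ\frac{1}{I_{11}}\circ D\circ\frac{1}{KI_{11}}\circ D\circ\frac{1}{I_{11}}\circ D\circ\frac{1}{I_0}. \]
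Lemma~\ref{lem:descent} shows that $B_1\in\msc{K}_p$. Then all $B_m$ lie in $\msc{K}_p$, since $B_{m+1}=DB_m+B_1B_m$.

Next, $D\circ I_0^{-1}=I_0^{-1}\circ(D-B_1)$, so $\msc{L}=\msc{L}'\circ(D-B_1)$, where $\msc{L}'$ has the form required by Lemma~\ref{lem:descent} with $y=I_0I_{11}$. Division by the monic operator $D-B_1$ shows that $\msc{L}'$ has coefficients in $\msc{K}_p$. Hence $A+B_1\in\msc{K}_p$.

The last statement follows because $I_0^{2-2g}F_g=(\kappa Y)^{1-g}P_g$ and $P_g\in\msc{R}\otimes\Q$.
\end{proof}

\subsection{Passage to the limit}

\begin{thm}\label{thm:modular}
We have $G_w^*\in\msc{M}_w$ for every weight $w\neq 0,-2$, and $\Phi_p\in\msc{M}_{-2}$. If $p>k$, then $\msc{M}_{-2}\cap\Q_p=0$.
\end{thm}

\begin{proof}
Write $w=w_0+(p-1)s$, and choose integers $s_i$ with $w_i=w_0+(p-1)s_i\to w$. By Corollary~\ref{cor:generators},
\[ I_0^{-w_0}u^{-s_i}G_{w_i} = T_0^{-s_i}I_0^{-w_i}G_{w_i}\in\msc{K}_p[\tfrac1p]. \]
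Lemma~\ref{lem:hasse} gives $u\equiv 1\pmod p$, so $u^{-s_i}$ tends to $u^{-s}$. By Theorem~\ref{thm:kummer}, the left side tends to $I_0^{-w_0}u^{-s}G_w^*$. A convergent sequence has bounded denominators, so~\eqref{eqn:saturated} and the closedness of $\msc{K}_p$ place the limit in $\msc{K}_p[\frac1p]$. The same argument applied to $(w_i+2)G_{w_i}$ with $w_i\to-2$ shows that $\Phi_p\in\msc{M}_{-2}$.

If $\msc{M}_{-2}$ contains a nonzero scalar, then $I_0^2\in\msc{K}_p$ by~\eqref{eqn:saturated}. Its reduction $R\in\F_p(q)$ satisfies $R^{p-1}T_0^2=1$, so $p-1$ divides $2\lfloor\frac{p-1}{k}\rfloor$. For $p>k$, this integer lies strictly between $0$ and $p-1$, a contradiction.
\end{proof}

\section{The polar part of the holomorphic ambiguity}

In this section, we will prove Theorem~\ref{thm:staudtintro}. From now on $p\geq 7$, so that $k$, $\kappa$, $r$, and the $a_i$ are units at $p$. We write $\msc{R}_{(p)} \coloneqq \msc{R}\otimes\Z_{(p)}$.

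\subsection{Integrality of the graph sum}

\begin{lem}\label{lem:aut}
If $\Gamma$ is a stable graph of genus $g\geq 2$ without legs and $p>g+1$, then $p\nmid|\Aut\Gamma|$.
\end{lem}

\begin{proof}
Suppose that $\sigma\in\Aut\Gamma$ has order $p$. There are at most $g$ vertices of positive genus, so $\sigma$ fixes them all. It also acts trivially on $H_1(\Gamma,\Q)$, whose dimension is less than $p-1$. Hence $\Gamma$ and $\Gamma/\sigma$ have the same Euler characteristic. As $\sigma$ acts freely away from the fixed subgraph $\Gamma^\sigma$, this is also the Euler characteristic of $\Gamma^\sigma$.

If $\Gamma^\sigma$ were empty, we would have $g=b_1(\Gamma)=1$. So it is nonempty, and the inequality $b_1(\Gamma^\sigma)\leq b_1(\Gamma)$ forces it to be connected with $b_1(\Gamma^\sigma)=b_1(\Gamma)$. Thus $\Gamma$ is obtained from $\Gamma^\sigma$ by attaching trees. A leaf outside $\Gamma^\sigma$ would be an unstable vertex of genus zero, so $\Gamma^\sigma=\Gamma$, a contradiction.
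\end{proof}

\begin{lem}\label{lem:integral}
Let $g\geq 2$.
\begin{enumerate}
\item If $p>2g+1$, then $f_g\in\Z_{(p)}[X]$ and $P_g\in\msc{R}_{(p)}$.
\item If $p=2g+1$, then $pf_g\in\Z_{(p)}[X]$ and
\[ pf_g\equiv(-1)^g\,2(\kappa Y)^{g-1}\,T_0I_0^2\,\Phi_p \pmod p. \]
\end{enumerate}
\end{lem}

\begin{proof}
We fix $p$ and induct on $g\leq\frac{p-1}{2}$. The graph without edges contributes $P_g$ to $f_g$. In every other graph, each vertex has genus $h<g$. The inductive hypothesis, the cases $h\leq 1$, and~\eqref{eqn:recursion} show that all the corresponding $P_{h,m}$ lie in $\msc{R}_{(p)}$. The edge factors lie in $\msc{R}$, so Lemma~\ref{lem:aut} gives
\begin{equation}\label{eqn:leading}
f_g-P_g\in\msc{R}_{(p)}\subset\Z_{(p)}[[q]].
\end{equation}
Since $X=-rq+O(q^2)$ and $r$ is a unit, a polynomial in $X$ is $p$-integral exactly when its $q$-expansion is.

If $p>2g+1$, then $F_g$ is $p$-integral by Lemma~\ref{lem:decomposition} and (B1). So are the $q$-expansions of $P_g$ and $f_g$, and (1) follows from~\eqref{eqn:leading}.

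If $p=2g+1$, Wilson's theorem gives $2g\,(2g-2)!\equiv\frac12\pmod p$. Theorem~\ref{thm:kummer}(4) then reads $pF_g\equiv(-1)^g\,2\Phi_p$. We also have $I_0^{2-2g}=I_0^{3-p}\equiv T_0I_0^2$ by Lemma~\ref{lem:hasse}, and $pf_g\equiv pP_g$ by~\eqref{eqn:leading}. This proves (2).
\end{proof}

\begin{defn}
Define $N \coloneqq (1-rq)^p\,T_0I_0^2\,\Phi_p\in\F_p[[q]]$.
\end{defn}

For $g=\frac{p-1}{2}$ we have $p+g-1=3g$, so Lemma~\ref{lem:integral} says that
\begin{equation}\label{eqn:N}
(1-rq)^{3g}\,pf_g\equiv(-1)^g\,2\kappa^{g-1}N \pmod p.
\end{equation}
The degree bound in Theorem~\ref{thm:feynman} now has the following consequence.

\begin{cor}\label{cor:polynomial}
The series $N$ is a polynomial of degree at most $\frac32(p-1)$, and it is divisible by $(1-rq)^3$.
\end{cor}

\subsection{Truncated periods}

In this subsection we work modulo $p$. We abbreviate $C \coloneqq \msc{C}(T_0,T_1,T_2,T_3)$.

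\begin{lem}\label{lem:degrees}
We have $\deg T_0^3<p$ and $\deg C<2p$.
\end{lem}

\begin{proof}
For $d<p$, the first expression in~\eqref{eqn:cd} shows that the reduction of $c_d(\eps)$ vanishes to order $\Delta(d/p)$ at $\eps=0$. Hence $\deg T_j<\alpha_{j+1}p$ for $j\leq 3$. Since $\alpha_1\leq\frac15$, $\alpha_2\leq\frac25$, and $\alpha_i+\alpha_{5-i}=1$, we find $\deg T_0^3<\frac35p$ and $\deg C<\frac65p$.
\end{proof}

\begin{lem}\label{lem:ode}
We have $I_{11}^{1-p}=1+D(T_1/T_0)$. Moreover, $N=C+bT_0^3$ for some differential constant $b$.
\end{lem}

\begin{proof}
The coefficient of $Q^m$ in $\kappa K$ is $\sum_{d\mid m}n_{0,d}d^3$ for $m\geq 1$, and the terms with $p\mid d$ vanish. Therefore $U(K)=K$ and
\begin{equation}\label{eqn:third}
\vartheta^3\Phi_p = \kappa(K-K^p).
\end{equation}
Since $U$ kills the image of $\vartheta$, we also obtain the following rule, in which $b$ and $b'$ are differential constants and $f\in\F_p[[q]]$:
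\begin{equation}\label{eqn:rule}
Kb=b'+\vartheta f \quad\Longrightarrow\quad b=b'/K^p.
\end{equation}

Adjoin a variable $\ell$ with $D\ell=1$, and let $T(\eps)=\sum_{d<p}c_d(\eps)q^d$. Working modulo $\eps^4$, the recursion for $c_d$ gives
\[ \msc{L}\big(e^{\eps\ell}T(\eps)\big) = -e^{\eps\ell}\,r^pq^p\,\frac{\prod_{i=1}^4\prod_{j=0}^{p-1}(\eps+\alpha_i+j)}{\prod_{j=1}^{p-1}(\eps+j)^4} = 0, \]
because for each $i$ one factor in the numerator reduces to $\eps$. Set $s=\ell+T_1/T_0$ and write
\[ e^{\eps\ell}T(\eps) = T_0\,e^{\eps s}(1+z_2\eps^2+z_3\eps^3). \]
Then $z_2,z_3\in\F_p[[q]]$, and comparing coefficients gives $C=-\frac{\kappa}{2}T_0^3z_3$. The quotient $T_0/I_0=I_0^{-p}$ is a differential constant. By~\eqref{eqn:pf}, the operator $\vartheta^2K^{-1}\vartheta^2$ therefore kills each of
\[ s, \qquad \frac{s^2}{2}+z_2, \qquad \frac{s^3}{6}+sz_2+z_3. \]
We use these three equations in turn.
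\begin{itemize}
\item Let $a=\vartheta s\in\F_p[[q]]$. The first equation shows that $K^{-1}\vartheta a$ is a differential constant, which vanishes by~\eqref{eqn:rule}. So $a$ is a differential constant. Now $aI_{11}=1+D(T_1/T_0)$, and $U_q(I_{11})=I_{11}$ by~\eqref{eqn:cartier}. Applying $U_q$ gives $a=I_{11}^{-p}$, which proves the first claim.
\item The second equation gives $a^2+\vartheta^2z_2=Kb_2$ for a differential constant $b_2$. By~\eqref{eqn:rule}, $b_2=a^2/K^p$.
\item We compute
\[ K^{-1}\vartheta^2\Big(\frac{s^3}{6}+sz_2+z_3\Big) = sb_2+K^{-1}\big(2a\vartheta z_2+\vartheta^2z_3\big). \]
Since $\vartheta^2(sb_2)=0$, the third equation shows that the last term is a differential constant. It vanishes by~\eqref{eqn:rule}.
\end{itemize}
It follows that $\vartheta^3z_3=-2a\vartheta^2z_2=-2a^3K^{-p}(K-K^p)$. By the definition of $K$, we have $a^3K^{-p}=I_0^{2p}Y^{-p}$. Comparing with~\eqref{eqn:third}, we see that
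\[ b \coloneqq I_0^{2p}Y^{-p}\Phi_p+\frac{\kappa}{2}z_3 \]
is killed by $\vartheta^3$, so it is a differential constant. Multiplying by $T_0^3$ and using $T_0I_0^p=I_0$ gives $bT_0^3=N-C$.
\end{proof}

\subsection{The coefficient of $q^p$}

Let $\beta \coloneqq -\chi\B_{p-3}/6$, so that $C_p=C+\beta T_0^3$.

\begin{lem}\label{lem:glaisher}
The rational number $c_{p,3}-p^{-3}c_{1,3}$ is $p$-integral, and
\[ -\frac{\kappa}{2}\big(c_{p,3}-p^{-3}c_{1,3}\big)\equiv\beta\,(r-2c_{1,0}) \pmod p. \]
\end{lem}

\begin{proof}
By Glaisher's congruences~\cite{glaisher}, the sums $\sum_{m=1}^{p-1}m^{-j}$ for $j=1,2,3$ are congruent to $-\frac13p^2\B_{p-3}$ modulo $p^3$, to $\frac23p\B_{p-3}$ modulo $p^2$, and to $0$ modulo $p$, respectively. Taking logarithms, we obtain
\[ \phi(t) \coloneqq \prod_{m=1}^{p-1}\Big(1+\frac{pt}{m}\Big)\equiv 1-\frac{p^3\B_{p-3}}{3}\,t(t+1) \pmod{p^4}. \]
Separate the factors with $p\mid m$ in the first expression of~\eqref{eqn:cd}. Because $\sum a_i=k$, the powers of $p$ and of $(p-1)!$ cancel, leaving
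\[ c_p(px) = c_1(x)\,\frac{\prod_{j=0}^{k-1}\phi(kx+j)}{\prod_{i}\prod_{j=0}^{a_i-1}\phi(a_ix+j)}. \]
For any $a\geq 1$, we have $3\sum_{j=0}^{a-1}(ax+j)(ax+j+1)=a^3\big((1+x)^3-x^3\big)-a$. Using $k^3-\sum a_i^3=-3\chi/\kappa$, we find
\[ c_p(px)\equiv c_1(x)\Big(1-\frac{2\beta}{\kappa}\,p^3\big((1+x)^3-x^3\big)\Big) \pmod{p^4}. \]

We now compare coefficients of $x^3$. The polynomial $r\prod_i(x+\alpha_i)$ has leading coefficient $r$. Its value at $x=-1$ is $r\prod_i\alpha_i=c_{1,0}$, since $\alpha_i+\alpha_{5-i}=1$. Dividing it by $1+x$ with remainder shows that the coefficient of $x^3$ in $c_1(x)(1+x)^3$ is $r-c_{1,0}$. Hence
\[ p^3c_{p,3}\equiv c_{1,3}-\frac{2\beta}{\kappa}\,p^3(r-2c_{1,0}) \pmod{p^4}. \qedhere \]
\end{proof}

\begin{thm}\label{thm:staudt}
We have $N\equiv C_p\not\equiv 0\pmod p$. In particular, $(1-rq)^3$ divides $C_p$ modulo $p$, and for $g=\frac{p-1}{2}$,
\[ pf_g\equiv(-1)^g\,2\kappa^{g-1}\,\frac{C_p}{(1-rq)^{3g}} \pmod p. \]
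\end{thm}

\begin{proof}
Write the differential constant of Lemma~\ref{lem:ode} as $b=\sum_jb_jq^{pj}$. By Corollary~\ref{cor:polynomial} and Lemma~\ref{lem:degrees}, the product $bT_0^3=N-C$ is a polynomial of degree less than $2p$. Since $\deg T_0^3<p$, its coefficient of $q^{pj}$ is $b_j$. Hence $b=b_0+b_1q^p$, and it suffices to prove that $N\equiv C_p$ modulo $(p,q^{p+1})$.

We first work in $\Q_p[[q]]$ modulo $q^{p+1}$. Here $I_j=T_j+c_{p,j}q^p$, and the value of $(T_0,T_1,T_2,T_3)$ at $q=0$ is $(1,0,0,0)$. Theorem~\ref{thm:mirror} gives
\[ I_0^3\msc{F} = C-\frac{\kappa}{2}c_{p,3}\,q^p \qquad\text{and}\qquad n_{0,1}=-\frac{\kappa}{2}c_{1,3}. \]
Since $\Phi_p-\Phi_p(0)=\msc{F}(Q)-p^{-3}\msc{F}(Q^p)$, we obtain
\[ I_0^3\Phi_p = \Phi_p(0)I_0^3+C-\frac{\kappa}{2}\big(c_{p,3}-p^{-3}c_{1,3}\big)q^p. \]
We now reduce modulo $p$. Lemma~\ref{lem:hasse} gives $I_0^3\equiv T_0^3+3c_{1,0}q^p$. Together with~\eqref{eqn:constant} and Lemma~\ref{lem:glaisher}, this yields
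\[ I_0^3\Phi_p\equiv C_p+\beta(r+c_{1,0})q^p. \]
Finally, $N=(1-rq)^pI_0^{-p}\cdot I_0^3\Phi_p$, and $(1-rq)^pI_0^{-p}\equiv 1-(r+c_{1,0})q^p$. As $C_p(0)=\beta$, the two corrections cancel, so $N\equiv C_p$.

The coefficients of $Q$ and $Q^2$ in $\Phi_p$ are $n_{0,1}$ and $n_{0,2}+n_{0,1}/8$. In the four rows of Table~\ref{tab:data}, the only prime factor of $n_{0,1}$ larger than $5$ is $23$, $73$, $461$, and $17$, respectively, and it does not divide $n_{0,2}$. Hence $N\neq 0$. The remaining statements follow from Corollary~\ref{cor:polynomial} and~\eqref{eqn:N}.
\end{proof}

Combining this with Theorem~\ref{thm:kummer}(4) determines the $p$-part of the denominator of $F_g$, along with its leading polar term, for every $g$ in an arithmetic progression.

\begin{cor}\label{cor:denominator}
Let $p\geq 7$ and suppose that $p-1$ divides $2g$. Then
\[ (-1)^g\,2gp\,(2g-2)!\,F_g\equiv\frac{C_p}{(1-rq)^p\,T_0I_0^2}\not\equiv 0 \pmod p. \]
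\end{cor}

\section{Congruences for Gopakumar-Vafa invariants}

We will now prove the last result of the introduction. Call $f\in\F_p[[Q]]$ \textit{recurrent} if the set $\{U^jf\}_{j\geq 0}$ is finite. The recurrent series form a vector space containing $\F_p$.

\begin{lem}\label{lem:recurrent}
If $w\in\Z$ and $R\in\F_p(q)\cap\F_p[[q]]$, then $I_0^wR$ is recurrent.
\end{lem}

\begin{proof}
Let $W \coloneqq T_0^w\big(1+D(T_1/T_0)\big)\in\F_p(q)$. Lemmas~\ref{lem:hasse} and~\ref{lem:ode} give $I_0^wI_{11}=W(I_0^wI_{11})^p$. By~\eqref{eqn:cartier}, it follows that
\[ U(I_0^wR) = I_0^w\,U_q(WR). \]
Choose a common denominator $v$ of $W$ and $R$ with $v(0)=1$. For any polynomial $f$, we have
\[ U_q\Big(W\cdot\frac{f}{v^2}\Big) = \frac{U_q(Wv^{2p-2}f)}{v^2}. \]
The numerator is a polynomial of degree at most $\frac1p\big(\deg f+\deg(Wv^{2p-2})\big)$. Therefore, for large $n$, the finite set $\{f/v^2:\deg f\leq n\}$ contains $R$ and is preserved by the map $R'\mapsto U_q(WR')$.
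\end{proof}

\begin{thm}\label{thm:periodic}
Let $g\neq 1$ and let $p\geq 7$ be a prime with $p>2g+1$. Then $S_g \coloneqq \sum_{d\geq 1}n_{g,d}Q^d$ is recurrent modulo $p$. Equivalently, there are $j_0\geq 0$ and $e\geq 1$ such that $n_{g,p^{j+e}d}\equiv n_{g,p^jd}\pmod p$ for all $j\geq j_0$ and $d\geq 1$.
\end{thm}

\begin{proof}
For $w\in\Z$, define an operator on $Q\F_p[[Q]]$ by
\[ M_w(Q^d) \coloneqq \sum_{p\nmid m}m^{w-1}Q^{md}. \]
It is invertible and commutes with $U$, so $f$ is recurrent exactly when $M_wf$ is.

By Theorem~\ref{thm:staudt} and Lemma~\ref{lem:recurrent}, the series $\Phi_p=\Phi_p(0)+M_{-2}S_0$ is recurrent. This settles the case $g=0$.

Now let $g\geq 2$ and $w=2g-2$. The series $G_w$ is $p$-integral because $p>2g+1$. By Corollary~\ref{cor:generators} and~\eqref{eqn:saturated}, the reduction of $I_0^{-w}G_w$ is rational, so $G_w$ is recurrent. Lemma~\ref{lem:decomposition} gives
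\[ G_w-G_w(0)\equiv M_w\Big(\frac{\B_{w+2}}{w+2}S_0+\sum_{h=2}^g\gamma_h(w)S_h\Big) \pmod p. \]
Since $\gamma_g(w)=\pm w!$ is a unit, the theorem follows by induction on $g$.
\end{proof}

\end{document}
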